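\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\pr}[1]{\mathbb{P}\left(#1\right)}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Adv}{Adv}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\ran}{ran}

\title[Security of linear substitution-permutation networks]{Near-optimal security for linear substitution-permutation networks with a single S-box}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $E$ be the $r$-round substitution-permutation network of width $w\ge2$ built from one public random permutation $S$ of a field with $N$ elements, a fixed invertible matrix and independent round keys. We prove that, if the matrix is MDS and $r\ge 61$, then distinguishing $E$ from a random permutation requires $N^{1-O(1/(rw))}$ adaptive queries to $E$, $S$ and their inverses. This is best possible up to the implicit constant. For any matrix with full diffusion, such as a matrix of the shape used in AES, we obtain the bound $N^{1-O(1/r)}$. The best previous bound for networks with linear layers was $N^{2/3}$.
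\end{abstract}

\maketitle

\section{Introduction}

A basic question in symmetric cryptography is how much security can be obtained by repeating a small non-linear operation between layers of linear mixing. Ciphers of this kind, which include AES, are called substitution-permutation networks, and they have a standard probabilistic model. Let $\FF$ be a field with $N$ elements, let $w\ge 2$, and fix an invertible $w\times w$ matrix $M$ over $\FF$. Let $S$, the \emph{S-box}, be a uniformly random permutation of $\FF$, which acts on $\FF^w$ coordinate by coordinate. Let the \emph{keys} $k_1,\dots,k_{r+1}\in\FF^w$ be uniform, and independent of each other and of $S$. The $r$-round \emph{linear network} is the permutation $E$ of $\FF^w$ given by
\begin{equation}\label{eq:spn}
u_1=x+k_1,\qquad v_i=S(u_i),\qquad u_{i+1}=Mv_i+k_{i+1},\qquad E(x)=v_r+k_{r+1}.
\end{equation}

A distinguisher is given oracle access either to $(E,S)$ or to $(\Pi,S)$, where $\Pi$ is an independent uniformly random permutation of $\FF^w$. It has unlimited computing power and makes at most $q$ adaptive queries, forwards or backwards, to each of its two oracles. We write $\Adv(q)$ for the largest possible difference between its acceptance probabilities in the two cases. With $N$ queries the distinguisher learns all of $S$ and can search through the keys. The problem is to decide how close to $N$ we may take $q$ while $\Adv(q)$ remains small.

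The analogous problem for $w=1$, that of key-alternating ciphers, is well understood. Chen and Steinberger~\cite{CS} proved that the threshold is $N^{r/(r+1)}$ when the rounds use independent permutations, as conjectured by Bogdanov et al.~\cite{BKL}. Their result was extended to a single permutation by Yu, Wu, Yu, Cao and Dong~\cite{YWY}; see also Naito, Sasaki and Sugawara~\cite{NSS}.

For $w\ge2$ two evaluations of the cipher may share an S-box entry in any round, and much less is known. Dodis, Katz, Steinberger, Thiruvengadam and Zhang~\cite{DKS} showed that two linear rounds are insecure, and that three rounds with a suitable matrix are secure for $q\ll N^{1/2}$. Cogliati et al.~\cite{CDK} obtained bounds which approach $N$ as $r$ grows, but only after replacing the linear layers by keyed non-linear permutations with a universal hashing property. They asked for bounds beyond $N^{1/2}$ for linear networks and, more generally, for tight bounds for $r$ rounds. Gao, Guo, Wang, Wang and Wen~\cite{GGW} reached $N^{2/3}$ with four linear rounds, using independent S-boxes and a suitable matrix. To our knowledge no better bound was known for any number of rounds. Other lines of work study secret random S-boxes~\cite{BV,LPTV,MV}, or a bounded number of queries to a network with a fixed S-box (see~\cite{BLS} and the references therein).

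We prove that the security of linear networks does approach $N$, even with a single S-box, and we determine the rate of approach up to a constant factor. Recall that $M$ is \emph{MDS} if all of its square submatrices are non-singular. Throughout the article $q\ge 1$ and
\[
\theta\,:=\,\frac{(rw)^4\,q}{N}\,.
\]

\begin{theorem}\label{thm:mds}
Let $M$ be MDS and let $h=\lceil w/17\rceil\,\lfloor r/61\rfloor$. Then
\[
\Adv(q)\,\le\,\theta+q\,\theta^{h}\,.
\]
\end{theorem}

\begin{remark}\label{rem:tight}
For fixed $r$ and $w$ the bound tends to zero when $q\ll N^{1-1/(h+1)}$. On the other hand, $80N^{1-1/(rw+1)}$ queries suffice to distinguish, whatever the matrix (Proposition~\ref{prop:attack}). So for $r\ge61$ the number of queries required is $N^{1-\Theta(1/(rw))}$, with absolute implicit constants.
\end{remark}

\begin{remark}
The theorem is uniform in $r$ and $w$. With $rw=O(w+\log N)$ we may arrange that $h\ge1+\log_2N$, and then $\Adv(q)\le 2(rw)^4q/N$.
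\end{remark}

Many ciphers use a sparse matrix. The \emph{diffusion depth} of $M$ is the least $d\ge1$ such that, for both $A=M$ and $A=M^{-1}$ and for all $j,j'\in[w]$, there is a sequence $j=j_0,j_1,\dots,j_d=j'$ with $A_{j_tj_{t-1}}\ne0$ for all $t\in[d]$. We say that $M$ has \emph{full diffusion} if such a $d$ exists. An MDS matrix has depth $1$, and the composition of ShiftRows and MixColumns in AES has depth $2$.

\begin{theorem}\label{thm:general}
Let $M$ have diffusion depth $d$ and let $h=\lfloor r/(12d+25)\rfloor$. Then
\[
\Adv(q)\,\le\,\theta+q\,\theta^{h}\,.
\]
\end{theorem}

\begin{remark}
Full diffusion is necessary. Without it, for every $r$, some output coordinate of $E$ or of $E^{-1}$ does not depend on some input coordinate, and two queries detect this.
\end{remark}

Both results are consequences of a pointwise estimate, in which the known part of the S-box, the plaintexts and the ciphertexts are all arbitrary. To state it we define parameters $a$ and $D$ in two cases.
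\begin{enumerate}
\item[(A)] $M$ has diffusion depth $d$, and $a=1$, $D=d+1$.
\item[(B)] $M$ is MDS, $w\ge18$, and $a=\lceil w/17\rceil$, $D=4$.
\end{enumerate}

\begin{theorem}\label{thm:point}
Assume \textup{(A)} or \textup{(B)}, and let $m=\lfloor r/(12D+13)\rfloor$. Let $\sigma$ be a partial injection from $\FF$ to $\FF$ defined on at most $q$ points. Let $x_1,\dots,x_q\in\FF^w$ be distinct, and let $y_1,\dots,y_q\in\FF^w$ be distinct. Then
\[
\pr{E(x_\ell)=y_\ell\ \text{for all }\ell\in[q]\ \big|\ S\text{ extends }\sigma}\,\ge\,\Big(1-\frac{\theta}{2}-q\,\theta^{am}\Big)N^{-wq}\,.
\]
\end{theorem}

As an application, fix $w$ and $\eps\in(0,1/2)$, and ask how many S-box calls per block are needed for security against $N^{1-\eps}$ queries as $N\to\infty$. By Theorem~\ref{thm:mds}, an MDS matrix and $r=61\lceil 17/(\eps w)\rceil$ rounds are enough. By Remark~\ref{rem:tight}, every linear network needs $rw\ge1/\eps-1$. Since also $rw\ge w$, the answer is $\Theta(w+1/\eps)$.

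The proof of Theorem~\ref{thm:point} uses the method of switchings, familiar from the study of random regular graphs~\cite{MW}. We evaluate the network forwards from each $x_\ell$ and backwards from each $y_\ell$. We then cross the two evaluations over at places where they share few S-box entries with the others. This reduces the problem to a tail bound for the number of shared entries under the \emph{unconditioned} law of the network, which we prove by exposing the rounds one at a time. Our treatment of differences in that step is related to the wide trail strategy~\cite{DR} and to the arguments of~\cite{BV,LPTV}. The passage from Theorem~\ref{thm:point} to $\Adv(q)$ is Patarin's H-coefficient method~\cite{P}, in the pointwise form used by Hoang and Tessaro~\cite{HT}.

\subsection{Layout of the article}

Section~\ref{sec:overview} contains notation and four elementary lemmas. In Section~\ref{sec:main} we give the switching argument and deduce the three theorems from a tail bound, Proposition~\ref{prop:crowd}. That proposition is proved in Section~\ref{sec:crowd}. The attack mentioned in Remark~\ref{rem:tight} is analysed in Section~\ref{sec:LB}, and Section~\ref{sec:final} lists some questions which remain.

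\section{Overview and Auxiliary results}\label{sec:overview}

Here we set up the language of the proof (Section~\ref{sec:notation}) and state the estimates that we need for one linear layer and for one evaluation (Section~\ref{sec:aux}). Their proofs follow in Section~\ref{sec:auxproofs}.

\subsection{Notation}\label{sec:notation}

Until the end of Section~\ref{sec:crowd} we work in the setting of Theorem~\ref{thm:point}, and $S$ is a uniformly random extension of $\sigma$ unless we say otherwise. The theorem is trivial if $m=0$ or $\theta\ge1$, so we assume that $m\ge1$ and $\theta<1$. Set
\[
R:=rw,\quad Q:=3Rq,\quad \lambda:=8(a-1),\quad L:=2(D+1)m,\quad \omega:=\max\{\theta^a,1/N\}.
\]
Since $D\ge2$ we have
\begin{equation}\label{eq:small}
r\ge37,\qquad R\ge74,\qquad N>R^4q,\qquad \frac{wQ}{N}=\frac{3\theta}{rR^2}\le\frac{\theta}{12R^2}\,.
\end{equation}
We write $(n)_e$ for the falling factorial.

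A \emph{table} is a partial injection from $\FF$ to $\FF$, regarded as a set of pairs, which we call its \emph{entries}. Given the keys, a \emph{trail} is a sequence $(u_i,v_i)_{i=1}^r$ of pairs of vectors in $\FF^w$ such that $u_{i+1}=Mv_i+k_{i+1}$ for $1\le i<r$. It \emph{starts} at $u_1-k_1$ and \emph{ends} at $v_r+k_{r+1}$. A trail has $R$ \emph{slots} $(i,j)\in[r]\times[w]$. The slot $(i,j)$ lies in \emph{round} $i$, and has \emph{input} $u_{i,j}$, \emph{output} $v_{i,j}$ and \emph{entry} $(u_{i,j},v_{i,j})$. For $1\le i<r$, \emph{wire} $i$ of the trail is the pair $(v_i,u_{i+1})$. It has $2w$ coordinates, namely $w$ outputs and $w$ inputs.

The definition of a trail does not involve $S$. For $z\in\FF^w$ we write $\gamma(z)$ for the trail obtained from~\eqref{eq:spn} with $x=z$, and $u_{i,j}(z)$ for its inputs. These inputs, and the outputs, depend only on $S$ and $k_1,\dots,k_r$. Note that $\sigma$ and any $q+1$ trails have at most $Q$ entries in total.

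We say that $z'$ \emph{strikes} the slot $(i,j)$ of $\gamma(z)$ if $u_{i',j'}(z')=u_{i,j}(z)$ for some $i'>i$ and some $j'$. A set $X\subseteq\FF^w$ is \emph{degenerate} if, for some $z\in X$, either $\gamma(z)$ has a repeated input, or some $z'\in X\setminus\{z\}$ strikes two slots of $\gamma(z)$.

Finally, $E^{-1}$ is itself a linear network, with S-box $S^{-1}$, matrix $M^{-1}$ and independent uniform keys. Its trails are those of $E$ read backwards. Conditions (A) and (B) are unchanged when $M$ is inverted, so everything we prove about $E$ applies to $E^{-1}$.

\subsection{Auxiliary results}\label{sec:aux}

The first lemma counts the ways to complete a partly specified wire while avoiding a table. The main term depends only on the number of specified coordinates and on the size of the table.

\begin{lemma}\label{lem:wire}
Fix $k\in\FF^w$. In the equation $u=Mv+k$, prescribe the values of at most $\lambda$ coordinates of $v$ and at most $\lambda$ coordinates of $u$, say $s$ in total. Call the other coordinates free.
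\begin{enumerate}
\item[(i)] There are $N^{w-s}$ solutions. In a uniformly random solution any $a$ free coordinates are independent and uniform. The same holds for any two free coordinates of $v$, and for any two free coordinates of $u$.
\item[(ii)] Let $\tau$ be a table with $pN\le Q$ entries. The number of solutions in which the free coordinates of $v$ avoid $\ran\tau$ and the free coordinates of $u$ avoid $\dom\tau$ is
\[
N^{w-s}(1-p)^{2w-s}\big(1\pm2(2wp)^a\big)\,.
\]
\end{enumerate}
\end{lemma}

We shall repeatedly use the following fact about sampling without replacement.

\begin{lemma}\label{lem:rank}
Let $S$ be a uniformly random extension of a table $\tau$, and let $c_1,\dots,c_s$ be distinct points outside $\dom\tau$, where $|\tau|+s\le Q$. A system of affine equations in $S(c_1),\dots,S(c_s)$ whose linear part has rank $\rho$ holds with probability at most $(2/N)^\rho$.
\end{lemma}

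The next lemma says that an evaluation is spread out once it has passed through two consecutive rounds in which few of its inputs are already known.

\begin{lemma}\label{lem:spread}
Fix the keys, and let $S$ be a uniformly random extension of a table $\tau$ with $|\tau|\le Q$. Let $z\in\FF^w$, $b\in\FF$, $j\in[w]$ and $i+2\le i'\le r$. With probability at most $4/N$ all of the following hold: $\gamma(z)$ has no repeated input, it has at most $\lambda$ inputs in $\dom\tau$ in each of the rounds $i$ and $i+1$, and $u_{i',j}(z)=b$.
\end{lemma}

Lastly, degenerate sets are rare.

\begin{lemma}\label{lem:degen}
If $|X|\le q$ and $z\notin X$, then the probability that $X\cup\{z\}$ is degenerate while $X$ is not is at most $R^2/N$. In particular, $X$ is degenerate with probability at most $qR^2/N$.
\end{lemma}

\subsection{Proofs of auxiliary results}\label{sec:auxproofs}

\begin{proof}[Proof of Lemma~\ref{lem:wire}]
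In case (A) we have $\lambda=0$ and $a=1$, so (i) holds because $M$ is invertible. In case (B) any $w$ of the $2w$ linear forms $v_j$, $(Mv)_j$ are independent. Then (i) follows from $a\ge2$ and $2\lambda+a=17a-16\le w$.

For (ii), let $f=2w-s$ and let $\pi$ be the proportion of solutions which avoid the table. By (i) and the Bonferroni inequalities, the difference
\[
\pi-\sum_{t=0}^{a-1}\binom ft(-p)^t
\]
lies between $0$ and $\binom fa(-p)^a$. The same is true with $(1-p)^f$ in place of $\pi$. Hence $|\pi-(1-p)^f|\le(2wp)^a$. Since $(1-p)^f\ge1-2wp\ge1/2$, the result follows.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:rank}]
Choose $\rho$ variables whose columns are independent, and expose the other variables first. The system then allows at most one value for each chosen variable. When exposed in turn, each is uniform on at least $N-Q\ge N/2$ values.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:spread}]
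Let $n=N-|\tau|$. Define a matrix $P$ indexed by $\FF$ as follows: $P(u,v)=1$ if $(u,v)\in\tau$, $P(u,v)=1/n$ if $u\notin\dom\tau$ and $v\notin\ran\tau$, and $P(u,v)=0$ otherwise. This matrix is doubly stochastic. Consider the Markov chain which generates a trail from $z$ by drawing the output of each slot independently from the row of $P$ given by its input.

Take a trail from $z$ which is consistent with $\tau$, has no repeated input, and has $e$ inputs outside $\dom\tau$. It has probability $n^{-e}$ in the chain, and it equals $\gamma(z)$ with probability at most $1/(n)_e\le2n^{-e}$, by~\eqref{eq:small}. So it suffices to prove the bound $2/N$ for the chain, and in doing so we drop the condition on repeated inputs.

Condition on a value of $u_i$ with at most $\lambda$ coordinates in $\dom\tau$. Fix $v\in\FF^w$ and let $J=\{t:v_t\in\ran\tau\}$. If $v_{i+1}=v$, then $J$ is exactly the set of coordinates of $u_{i+1}$ which lie in $\dom\tau$, and their values are determined by $v$. Suppose that $|J|\le\lambda$. By Lemma~\ref{lem:wire}(i), these values impose $|J|$ independent equations on the random coordinates of $v_i$. Therefore $v_{i+1}=v$ with probability at most
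\[
n^{-|J|}\,n^{-(w-|J|)}\,\le\,2N^{-w}.
\]
Thus the law of $v_{i+1}$, restricted to the event that rounds $i$ and $i+1$ are as required, gives mass at most $2N^{-w}$ to every point. All later steps of the chain are doubly stochastic, so the same bound holds for $u_{i'}$. We finish by summing over the $N^{w-1}$ vectors with $j$th coordinate $b$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:degen}]
Fix $S$ and expose the key coordinates $k_{i,j}$ in lexicographic order. The input of slot $(i,j)$ of any evaluation is $k_{i,j}$ plus a quantity which has already been exposed. Hence $\gamma(z)$ has a repeated input with probability at most $\binom R2/N$.

Suppose that there are no repeated inputs, and that $z'$ strikes two slots of $\gamma(z'')$. Then two distinct slots of $\gamma(z')$ each repeat an input from an earlier round of $\gamma(z'')$. For a given ordered pair $(z',z'')$ this has probability at most $\binom R2R^2/N^2$. At most $2q$ ordered pairs involve $z$, so the total is at most $R^2/(2N)+\theta/N\le R^2/N$. The last assertion follows by adding the elements of $X$ one at a time.
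\end{proof}

\section{Proof of Theorem~\ref{thm:point}}\label{sec:main}

Given the keys, a \emph{configuration} is a list of $q$ pairs of trails $(\gamma_\ell,\gamma'_\ell)$ such that each $\gamma_\ell$ starts at $x_\ell$, and such that $\sigma$ and the entries of all $2q$ trails together form a table. A slot of the $\ell$th pair is \emph{pinned} if its entry belongs to $\sigma$ or occurs in another pair. Wire $i$ is \emph{light} for $\ell$ if each of $\gamma_\ell$ and $\gamma'_\ell$ has at most $\lambda$ pinned slots in round $i$, and at most $\lambda$ in round $i+1$. The configuration is \emph{good} if, for every $\ell$,
\begin{enumerate}
\item[(G1)] the $2R$ slots of the $\ell$th pair have distinct entries, and
\item[(G2)] at least $m$ wires are light for $\ell$.
\end{enumerate}
Let $G$ be the event that the configuration
\[
\gamma_\ell=\gamma(x_\ell),\qquad\gamma'_\ell=\gamma\big(E^{-1}(y_\ell)\big)\qquad(\ell\in[q])
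\]
is good. The theorem rests on two propositions. The first compares the probability we want with that of $G$.

\begin{prop}\label{prop:switch}
Let $\delta=2(\theta/R^2)^{am}+8R^2/N$. Then
\[
\pr{E(x_\ell)=y_\ell\ \text{for all }\ell\in[q]}\,\ge\,(1-\delta)^q\,\pr{G}\,N^{-wq}\,.
\]
\end{prop}

The second will show that $G$ is likely. Let $z\in X\subseteq\FF^w$. We call a round \emph{crowded} for $(z,X)$ if more than $4(a-1)$ slots of $\gamma(z)$ in that round have an entry which belongs to $\sigma$ or occurs in $\gamma(z')$ for some $z'\in X\setminus\{z\}$.

\begin{prop}\label{prop:crowd}
Let $|X|\le q+1$ and $z\in X$. The probability that $X$ is not degenerate and more than $(D+1)(m-1)$ of the rounds $L+1,\dots,r$ are crowded for $(z,X)$ is at most $5\omega^m/R$.
\end{prop}

\subsection{The switching -- Proof of Proposition~\ref{prop:switch}}

Fix the keys. The \emph{weight} of a configuration is the probability that $S$ contains all of its entries. This is $1/(N-|\sigma|)_e$, where $e$ is the number of its distinct entries outside $\sigma$. For $0\le\ell\le q$, let $W_\ell$ be the total weight of the good configurations in which $\gamma_t$ ends at $y_t$ for all $t\le\ell$, and $\gamma'_t$ ends at $y_t$ for all $t>\ell$. A trail whose entries lie in $S$ is determined by its start, and also by its end. Hence
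\[
W_0=\pr{G}\qquad\text{and}\qquad W_q\le N^{wq}\,\pr{E(x_\ell)=y_\ell\ \text{for all }\ell\in[q]},
\]
where the probabilities are conditional on the keys, and the factor $N^{wq}$ counts the starts of the trails $\gamma'_\ell$. It is enough to prove that
\begin{equation}\label{eq:step}
W_\ell\,\ge\,(1-\delta)\,W_{\ell-1}\qquad(\ell\in[q]).
\end{equation}

Fix $\ell$ and all pairs other than the $\ell$th. Let $\tau$ be the table formed by $\sigma$ and the entries of these pairs, and let $p=|\tau|/N\le Q/N$. Call a pair $(\gamma,\gamma')$ \emph{admissible} if inserting it as the $\ell$th pair gives a good configuration. Call it \emph{open} if $\gamma'$ ends at $y_\ell$, and \emph{closed} if $\gamma$ ends at $y_\ell$. We show that the closed admissible pairs have at least $1-\delta$ times the total weight of the open ones. Summing over the other pairs then gives~\eqref{eq:step}.

The \emph{frame} of an admissible pair is obtained as follows. Record which slots are pinned, and select the first $m$ light wires $i_1<\dots<i_m$. For each selected wire $i$, and in both trails, erase the outputs of the unpinned slots of round $i$ and the inputs of the unpinned slots of round $i+1$. Keep all other values. The frame determines the starts and ends of the trails. It also determines the weight, which by (G1) depends only on the number of unpinned slots. Let $n(\phi)$ be the number of admissible pairs with frame $\phi$.

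Given a frame $\phi$ and $c\in\{0,1\}^m$, define $\phi^c$ by exchanging the round $i$ data of the two trails for every $i$ such that
\[
\sum_{t\,:\,i_t<i}c_t\quad\text{is odd}.
\]
In other words, we cross the two trails over at each wire $i_t$ with $c_t=1$.

\begin{lemma}\label{lem:frames}
For every frame $\phi$ there are positive numbers $\alpha_t,\beta_t$, for $t\in[m]$, such that
\begin{equation}\label{eq:ab}
\frac{|\alpha_t-\beta_t|}{\alpha_t+\beta_t}\,\le\,\Big(\frac{\theta}{R^2}\Big)^a
\end{equation}
and, for all $c\in\{0,1\}^m$,
\begin{equation}\label{eq:prod}
\Big(1-\frac{8R^2}{N}\Big)Z_c\,\le\,n(\phi^c)\,\le\,Z_c\,,\qquad\text{where}\quad Z_c:=\prod_{t=1}^m\alpha_t^{1-c_t}\beta_t^{c_t}\,.
\end{equation}
\end{lemma}

\begin{proof}
Passing from $\phi$ to $\phi^c$ leaves round $1$ in place and keeps the two sides of each unselected wire together. It does not change the set of light wires. Nor does it change the set of entries of $\tau$ which are used, so the other pairs keep the same pinned slots. Consequently, filling in the erased values of $\phi^c$ gives an admissible pair with frame $\phi^c$ if and only if
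\begin{enumerate}
\item[(a)] both trails satisfy $u_{i+1}=Mv_i+k_{i+1}$ at each selected wire, the new outputs avoid $\ran\tau$, and the new inputs avoid $\dom\tau$; and
\item[(b)] the $2R$ inputs are distinct, and the $2R$ outputs are distinct.
\end{enumerate}

Condition (a) splits into $2m$ separate problems of the kind in Lemma~\ref{lem:wire}(ii), two for each selected wire. At wire $i_t$ the frame supplies two partly specified output vectors and two partly specified input vectors. The bit $c_t$ alone decides which goes with which. Let $\alpha_t$ be the product of the numbers of solutions of the two problems when $c_t=0$, and let $\beta_t$ be the product when $c_t=1$. Then exactly $Z_c$ fillings satisfy (a).

The total number of prescribed coordinates at wire $i_t$ does not depend on $c_t$. By Lemma~\ref{lem:wire}(ii) there is therefore $K>0$ such that $\alpha_t$ and $\beta_t$ both lie in $[K(1-\xi)^2,K(1+\xi)^2]$, where $\xi=2(2wp)^a<1$. So the left side of~\eqref{eq:ab} is at most $2\xi\le(8wp)^a$, and~\eqref{eq:ab} follows from~\eqref{eq:small}.

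Now choose a filling which satisfies (a) uniformly at random. The $2m$ problems are solved independently. Each solution is a uniform solution of its linear equation, conditioned on an event of probability at least $1-2wp\ge1/2$. Consider two inputs, or two outputs. If neither was erased then they are distinct. Otherwise they are equal with probability at most $2/N$, by Lemma~\ref{lem:wire}(i). There are at most $4R^2$ such pairs, so (b) fails with probability at most $8R^2/N$. This proves~\eqref{eq:prod}.
\end{proof}

Let $\kappa=\prod_t(\alpha_t-\beta_t)/(\alpha_t+\beta_t)$, so that $|\kappa|\le(\theta/R^2)^{am}$. Call $c$ even or odd according to the parity of $\sum_tc_t$. Expanding the products $\prod_t(\alpha_t\pm\beta_t)$ gives
\[
\frac{\sum_{c\text{ odd}}Z_c}{\sum_{c\text{ even}}Z_c}\,=\,\frac{1-\kappa}{1+\kappa}\,\ge\,1-2|\kappa|\,.
\]
Together with~\eqref{eq:prod}, this shows that
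\begin{equation}\label{eq:parity}
\sum_{c\text{ odd}}n(\phi^c)\,\ge\,(1-\delta)\sum_{c\text{ even}}n(\phi^c)\,.
\end{equation}

By~\eqref{eq:prod} each $\phi^c$ is again the frame of an admissible pair. So, for each $c$, the map $\phi\mapsto\phi^c$ is a weight-preserving involution on frames. It exchanges the ends of the two trails exactly when $c$ is odd. Thus it permutes the open frames if $c$ is even, and maps them bijectively to the closed frames if $c$ is odd. Multiply~\eqref{eq:parity} by the weight determined by $\phi$, sum over the open frames $\phi$, and divide by $2^{m-1}$. This gives the required comparison and completes the proof of Proposition~\ref{prop:switch}.\qed

\subsection{The probability of a good configuration}

We now assume Proposition~\ref{prop:crowd} and bound $\pr{G}$. Let $X=\{x_1,\dots,x_q\}$ and $Y=\{y_1,\dots,y_q\}$, and set $x'_\ell=E^{-1}(y_\ell)$ and $y'_\ell=E(x_\ell)$.

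Since $k_{r+1}$ is uniform, $x'_\ell$ is uniform and independent of $(S,k_1,\dots,k_r)$. The events in Lemma~\ref{lem:degen} and Proposition~\ref{prop:crowd} depend only on $(S,k_1,\dots,k_r)$, so we may apply these results conditionally on $x'_\ell$. By symmetry the same holds for $y'_\ell$ and the network $E^{-1}$. Below, all notions concerning $Y$ refer to $E^{-1}$. We exclude the following events.
\begin{enumerate}
\item[(i)] $X$ or $Y$ is degenerate. This has probability at most $2qR^2/N$.
\item[(ii)] For some $\ell$, the trails $\gamma(x_\ell)$ and $\gamma(x'_\ell)$ share an entry. Given $(S,k_1,\dots,k_r)$, each input of $\gamma(x'_\ell)$ is uniform. So this has probability at most $qR^2/N$.
\item[(iii)] For some $\ell$, we have $x'_\ell\in X$ or $y'_\ell\in Y$. This has probability at most $2q^2/N^w\le2q/N$.
\item[(iv)] None of the above occurs, but some $X\cup\{x'_\ell\}$ or $Y\cup\{y'_\ell\}$ is degenerate. This has probability at most $2qR^2/N$.
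\item[(v)] None of the above occurs, but for some $\ell$ more than $(D+1)(m-1)$ of the rounds $L+1,\dots,r-L$ are crowded for one of
\[
(x_\ell,X),\qquad(x'_\ell,X\cup\{x'_\ell\}),\qquad(y_\ell,Y),\qquad(y'_\ell,Y\cup\{y'_\ell\}).
\]
This range of rounds is invariant under reversal. By Proposition~\ref{prop:crowd}, the probability is at most $20q\omega^m/R$.
\end{enumerate}

Suppose that none of these events occurs. Then (G1) holds, by (i) and (ii). Fix $\ell$. In a round which is crowded for none of the four pairs in (v), each of $\gamma_\ell$ and $\gamma'_\ell$ has at most $4(a-1)+4(a-1)=\lambda$ pinned slots. A round meets at most two wires, so the number of light wires is at least
\[
(r-2L-1)-8(D+1)(m-1)\,\ge\,r-12(D+1)m\,\ge\,m\,.
\]
Thus (G2) holds as well. Since $\omega^m\le\theta^{am}+1/N$, we obtain
\[
1-\pr{G}\,\le\,\frac{6qR^2}{N}+\frac{20}{R}\,q\theta^{am}\,.
\]
As $R\ge74$, it follows that
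\[
1-(1-\delta)^q\,\pr{G}\,\le\,\frac{14\theta}{R^2}+\Big(\frac{20}{R}+\frac{2}{R^2}\Big)q\theta^{am}\,\le\,\frac\theta2+q\theta^{am}\,.
\]
Theorem~\ref{thm:point} now follows from Proposition~\ref{prop:switch}.\qed

\subsection{Deduction of Theorems~\ref{thm:mds} and~\ref{thm:general}}

Both theorems are trivial if $\theta\ge1$ or $h=0$. Otherwise we may assume that the distinguisher is deterministic and makes exactly $q$ queries to each oracle, none of which repeats a known input-output pair. A transcript consists of a table $\sigma$ and pairs $(x_\ell,y_\ell)$ as in Theorem~\ref{thm:point}. An attainable transcript occurs exactly when the oracles agree with it. Its probability in either world is therefore $1/(N)_q$ times the probability that the first oracle maps each $x_\ell$ to $y_\ell$, given that $S$ extends $\sigma$. For $\Pi$ the latter probability is $1/(N^w)_q$.

By Theorem~\ref{thm:point}, the ratio of the probability of a transcript under $(E,S)$ to its probability under $(\Pi,S)$ is at least
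\[
\Big(1-\frac\theta2-q\theta^{am}\Big)\frac{(N^w)_q}{N^{wq}}\,\ge\,1-\frac\theta2-q\theta^{am}-\frac{q^2}{N^w}\,\ge\,1-\theta-q\theta^{am}\,.
\]
So the two laws of the transcript are within total variation distance $\theta+q\theta^{am}$. Case (A) gives Theorem~\ref{thm:general}, and case (B) gives Theorem~\ref{thm:mds} for $w\ge18$. For $w\le17$, Theorem~\ref{thm:mds} follows from Theorem~\ref{thm:general} with $d=1$.\qed

\section{Crowded rounds -- Proof of Proposition~\ref{prop:crowd}}\label{sec:crowd}

Fix $X$ with $|X|\le q+1$. For $z\in X$, we call the slot $(i,j)$ of $\gamma(z)$
\begin{itemize}
\item \emph{unclean} if $u_{i,j}(z)\in\dom\sigma$, or if $u_{i,j}(z)=u_{i',j'}(z')$ for some $z'\in X$ and some $(i',j')\ne(i,j)$ with $i'\le i$, and \emph{clean} otherwise;
\item \emph{twinned} if $u_{i,j}(z)=u_{i,j}(z')$ for some $z'\in X\setminus\{z\}$.
\end{itemize}
A slot whose entry belongs to $\sigma$, or occurs in $\gamma(z')$ for some other $z'\in X$, is unclean, twinned, or struck by $z'$. The first two possibilities depend only on the rounds up to $i$, and we treat them in Section~\ref{sec:bad}. Strikes depend on later rounds. In Section~\ref{sec:strikes} we control them by applying the results of Section~\ref{sec:bad} to the striking trails.

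\subsection{Unclean and twinned slots}\label{sec:bad}

Call round $i$ \emph{bad} for $z$ if, in this round, $\gamma(z)$ has at least $2a-1$ unclean slots or at least $a$ twinned slots. Let $\cF_i$ be the $\sigma$-algebra generated by $k_1,\dots,k_i$ and the first $i$ rounds of all the trails $\gamma(z')$ with $z'\in X$. Whether round $i$ is bad is determined by $\cF_i$.

\begin{lemma}\label{lem:bad}
For $z\in X$ and $D\le i\le r$ we have
\[
\pr{\text{round }i\text{ is bad for }z\ \big|\ \cF_{i-D}}\,\le\,\frac{4\omega}{R^2}\,.
\]
\end{lemma}

\begin{proof}
We expose each round $t$ in three steps. First we expose $k_t$, which determines the inputs of the round. Next we expose the values of $S$ at all these inputs except those of the clean slots of $\gamma(z)$. Finally we expose the outputs $\zeta_j$, $j\in C_t$, of the clean slots, where $C_t\subseteq[w]$ is the set of their positions. The inputs of the clean slots are distinct, and $S$ has not previously been exposed at any of them. So Lemma~\ref{lem:rank} applies to the $\zeta_j$.

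Given $\cF_{t-1}$, the slot $(t,j)$ of $\gamma(z)$ is unclean only if $k_t$ satisfies one of at most $Q$ equations of the form $k_{t,j}=b$ or $k_{t,j}-k_{t,j'}=b$ with $j'\ne j$. Suppose that at least $2a-1$ slots are unclean. Then the satisfied equations involve at least $2a-1$ variables. Each involves at most two, so some $a$ of them have independent linear parts. Therefore
\begin{equation}\label{eq:unclean}
\pr{w-|C_t|\ge2a-1\ \big|\ \cF_{t-1}}\,\le\,(wQ/N)^a\,.
\end{equation}

For $z'\in X\setminus\{z\}$ let $\Delta_t(z')=\{j:u_{t,j}(z')\ne u_{t,j}(z)\}$. This set is non-empty, because each round is a bijection. Within round $t$, the input of a clean slot can occur in $\gamma(z')$ only in the same position. So for each $j'\in[w]$,
\begin{equation}\label{eq:diff}
u_{t+1,j'}(z)-u_{t+1,j'}(z')\,=\,b+\sum_{j\in C_t\cap\Delta_t(z')}M_{j'j}\,\zeta_j\,,
\end{equation}
where $b$ is determined before the third step.

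\emph{Case \textup{(A)}.} By~\eqref{eq:unclean}, all slots of $\gamma(z)$ in rounds $i-d,\dots,i$ are clean, except with probability $(d+1)wQ/N$. Let $i-d\le t<i$, and suppose that $C_t=[w]$. If $M_{j'j}\ne0$ for some $j\in\Delta_t(z')$, then~\eqref{eq:diff} vanishes with probability at most $2/N$. So, except with probability $2dwq/N$, every such $j'$ belongs to $\Delta_{t+1}(z')$, for all these $t$ and all $z'$. By the definition of diffusion depth we then have $\Delta_i(z')=[w]$ for all $z'$, so that no slot of round $i$ is twinned. By~\eqref{eq:small}, the total probability of failure is at most $rw(Q+2q)/N\le4\theta/R^2$.

\emph{Case \textup{(B)}.} Here $a\ge2$ and $w\ge17a-16\ge4a-2$. By~\eqref{eq:unclean}, each of the rounds $i-3,\dots,i$ has at most $2a-2$ unclean slots, except with probability $4(wQ/N)^a$.

Let $t\in\{i-3,i-2\}$, and suppose that round $t$ has at most $2a-2$ unclean slots. If $|\Delta_t(z')|\ge2a$, then $|C_t\cap\Delta_t(z')|\ge2$. Since $M$ is MDS, \eqref{eq:diff} then vanishes for two given values of $j'$ with probability at most $4/N^2$. So, except with probability $4qw^2/N^2$, we have for both values of $t$ and all $z'$ that
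\begin{equation}\label{eq:grow}
|\Delta_t(z')|\ge2a\quad\Longrightarrow\quad|\Delta_{t+1}(z')|\ge w-1\,.
\end{equation}
If $|\Delta_{i-3}(z')|<2a$, then the MDS property gives
\[
|\Delta_{i-2}(z')|\,\ge\,w+1-|\Delta_{i-3}(z')|\,\ge\,2a\,.
\]
Otherwise $|\Delta_{i-2}(z')|\ge w-1\ge2a$ by~\eqref{eq:grow}. In both situations~\eqref{eq:grow} yields $|\Delta_{i-1}(z')|\ge w-1$.

Now fix distinct positions $j_1,\dots,j_a$ and points $z_1,\dots,z_a\in X\setminus\{z\}$, which need not be distinct. The set $C_{i-1}\cap\bigcap_s\Delta_{i-1}(z_s)$ has at least $w-(2a-2)-a\ge a$ elements. By~\eqref{eq:diff}, the coefficient matrix of the $a$ equations $u_{i,j_s}(z)=u_{i,j_s}(z_s)$ therefore contains an $a\times a$ submatrix of $M$. So these equations hold with probability at most $(2/N)^a$. Summing over the at most $(wq)^a$ choices bounds the probability of $a$ twinned slots. By~\eqref{eq:small}, the total probability of failure is at most
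\[
4\Big(\frac{wQ}{N}\Big)^a+\frac{4qw^2}{N^2}+\Big(\frac{2wq}{N}\Big)^a\,\le\,\frac{\theta^a}{R^2}+\frac1{R^2N}\,\le\,\frac{4\omega}{R^2}\,.\qedhere
\]
\end{proof}

For $s\le r$, call $z\in X$ \emph{$s$-regular} if at most $D(m-1)$ of the rounds $D,\dots,s$ are bad for $z$. If $z$ is not $s$-regular, then some $m$ of these bad rounds are congruent modulo $D$. There are at most $r^m$ choices for them, and we may apply Lemma~\ref{lem:bad} to each in turn. Since $r\le R/2$, this gives
\begin{equation}\label{eq:regular}
\pr{z\text{ is not }s\text{-regular}}\,\le\,\Big(\frac{4r\omega}{R^2}\Big)^m\,\le\,\frac{2\omega^m}{R}\,.
\end{equation}

\subsection{Strikes}\label{sec:strikes}

Call a slot \emph{late} if it lies in one of the rounds $L+1,\dots,r$.

\begin{lemma}\label{lem:strikes}
Let $z\in X$. The probability that $X$ is not degenerate and at least $am$ late slots of $\gamma(z)$ are struck by elements of $X$ is at most $3\omega^m/R$.
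\end{lemma}

\begin{proof}
If $X$ is not degenerate, then $z$ strikes no slot of $\gamma(z)$, and every other element of $X$ strikes at most one. So on the event in question there are $am$ distinct elements of $X\setminus\{z\}$, each of which strikes a late slot of $\gamma(z)$.

We first deal with striking elements $z'$ which are not $L$-regular. This property is determined by $S$ and $k_1,\dots,k_L$. For $L<i<i'$, the event $u_{i',j'}(z')=u_{i,j}(z)$ has probability $1/N$ given $S$ and $k_1,\dots,k_{i'-1}$. By~\eqref{eq:regular}, the probability that some such $z'$ strikes a late slot of $\gamma(z)$ is at most
\begin{equation}\label{eq:irr}
q\cdot\frac{2\omega^m}{R}\cdot\frac{R^2}{N}\,\le\,\frac{\omega^m}{R}\,.
\end{equation}

Now fix distinct $z_1,\dots,z_{am}\in X\setminus\{z\}$. We use a different order of exposure: first all the keys, then $\gamma(z)$, and then $\gamma(z_1),\dots,\gamma(z_{am})$ in turn. Let $\tau_t$ be the table formed by $\sigma$ and the entries of $\gamma(z),\gamma(z_1),\dots,\gamma(z_{t-1})$. Let $B_t$ be the event that
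\begin{enumerate}
\item[(a)] $\gamma(z_t)$ has no repeated input,
\item[(b)] for some $i<L$, it has at most $\lambda$ inputs in $\dom\tau_t$ in each of the rounds $i$ and $i+1$, and
\item[(c)] one of its late slots has the same input as a slot of $\gamma(z)$.
\end{enumerate}
The event $B_t$ is determined once $\gamma(z_t)$ has been exposed. Just before that, $S$ is a uniformly random extension of $\tau_t$. By Lemma~\ref{lem:spread}, summed over $i$ and over the two slots in (c), the conditional probability of $B_t$ is at most $4rR^2/N\le2R^3/N$. So the probability that $B_1,\dots,B_{am}$ all hold for some choice of $z_1,\dots,z_{am}$ is at most
\begin{equation}\label{eq:reg}
\Big(\frac{2R^3q}{N}\Big)^{am}\,=\,\Big(\frac{2\theta}{R}\Big)^{am}\,\le\,\frac{2\omega^m}{R}\,.
\end{equation}

It remains to check that $B_t$ holds whenever $X$ is not degenerate, $z_t$ is $L$-regular, and $z_t$ strikes a late slot of $\gamma(z)$. Conditions (a) and (c) are immediate. A slot of $\gamma(z_t)$ with input in $\dom\tau_t$ is unclean, twinned, or struck by one of $z,z_1,\dots,z_{t-1}$. As $X$ is not degenerate, at most $t\le am$ slots are of the last kind. Hence at most $m$ rounds contain $a$ or more of them. From the first $L$ rounds discard these rounds, the bad rounds for $z_t$, and the rounds $1,\dots,D-1$. The number discarded is at most
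\[
m+D(m-1)+(D-1)\,<\,L/2\,,
\]
so two consecutive rounds remain. Each of them has at most $(2a-2)+(a-1)+(a-1)\le\lambda$ inputs in $\dom\tau_t$, which proves (b). The lemma follows by adding~\eqref{eq:irr} and~\eqref{eq:reg}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:crowd}]
Suppose that $z$ is $r$-regular and that fewer than $am$ late slots of $\gamma(z)$ are struck by elements of $X$. Among the rounds $L+1,\dots,r$, at most $D(m-1)$ are bad, and at most $m-1$ contain $a$ or more struck slots. Each of the others has at most $4(a-1)$ slots which are unclean, twinned or struck, and so is not crowded. The proposition now follows from~\eqref{eq:regular} and Lemma~\ref{lem:strikes}.
\end{proof}

\section{Lower Bounds}\label{sec:LB}

We now bound $\Adv(q)$ from below, to show that the value of $h$ in Theorem~\ref{thm:mds} has the right order in $r$ and $w$, and that the value in Theorem~\ref{thm:general} has the right order in $r$. The attack is the generic one of Bogdanov et al.~\cite{BKL} and Ga\v{z}i~\cite{G}: query $S$ on a random set, and search for keys which explain several plaintext-ciphertext pairs. We include the analysis for completeness. As before, $R=rw$.

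\begin{prop}\label{prop:attack}
Let $r\ge1$, $w\ge2$ and $N\ge100R^2$, and let $M$ be any invertible matrix. If $q\ge80N^{1-1/(R+1)}$, then $\Adv(q)\ge1/2$.
\end{prop}

\begin{proof}
Let $p=(100R^2/N)^{1/(R+1)}\le1$, $s=\lceil pN\rceil$ and $T=2r+3$. Since $100R^2\le8^{R+1}$, we have $s\le10pN\le q$. The distinguisher chooses $A\subseteq\FF$ by including each element independently with probability $p$, and rejects if $|A|>10pN$. Otherwise it queries $S$ on $A$, and queries the first oracle on $s$ distinct uniformly random plaintexts. It accepts if, for some choice of keys, at least $T$ of the plaintexts have an evaluation which uses only inputs in $A$ and ends at the observed ciphertext.

Suppose that the first oracle is $\Pi$. For fixed $S$ and fixed keys, $\Pi$ agrees with the network on at least $T$ of the plaintexts with probability at most $\binom sT/(N^w)_T\le N^{-(w-1)T}$. There are $N^{(r+1)w}$ choices of keys, and $(w-1)T\ge(r+1)w+1$. So the distinguisher accepts with probability at most $1/N$.

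Suppose that the first oracle is $E$, and fix $S$ and the true keys. Let $\mu$ be the proportion of $z\in\FF^w$ for which all inputs of $\gamma(z)$ lie in $A$. Then $\mathbb{E}\mu\ge p^R$. For fixed $z$ and uniform $z'$, the trails $\gamma(z)$ and $\gamma(z')$ share an input with probability at most $R^2/N$. Hence $\operatorname{Var}\mu\le(R^2/N)\,\mathbb{E}\mu$, and Chebyshev's inequality gives
\[
\pr{\mu<p^R/2}\,\le\,\frac{4R^2}{Np^R}\,=\,\frac{p}{25}\,\le\,0.04\,.
\]
Condition on a set $A$ with $\mu\ge p^R/2$. The number of chosen plaintexts whose inputs all lie in $A$ is hypergeometric, with mean $s\mu\ge50R^2\ge2T$ and variance at most its mean. So it is less than $T$ with probability at most $4/(50R^2)\le0.02$. Finally, $|A|>10pN$ with probability at most $0.1$. The distinguisher therefore accepts with probability at least $0.84$.
\end{proof}

\section{Concluding remarks and open questions}\label{sec:final}

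For MDS matrices and $r\ge61$ we have shown that the number of queries needed to distinguish is $N^{1-\Theta(1/(rw))}$. We have not determined the exact exponent, and the constants in Theorem~\ref{thm:mds} and Proposition~\ref{prop:attack} are far apart. We have made no attempt to optimise ours. It would be interesting to know whether the true exponent is $1-(1+o(1))/(rw)$ as $r\to\infty$.

Our bounds exceed $N^{2/3}$ once $h\ge3$. For example, this holds for every MDS matrix when $r\ge111$, and for every MDS matrix with $w\ge35$ when $r\ge61$. They say nothing about very few rounds, and in particular do not decide whether three linear rounds can be secure beyond $N^{1/2}$. They also require $N>(rw)^4$, so they concern the structure of AES and not its actual parameters.

Finally, the independence of the round keys is used throughout the proof. Does the same exponent hold when all the round keys are derived from one element of $\FF^w$ by a linear key schedule?

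\end{document}
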